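# Time-periodic Einstein–Klein–Gordon spacetimes near anti-de Sitter space from a complex lapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein equations with negative cosmological constant, coupled to a real scalar field of conformal mass, have smooth time-periodic solutions that are not stationary and obey Dirichlet conditions at infinity. They are spherically symmetric and bifurcate from the lowest mode of four-dimensional anti-de Sitter space. Their periods fill a set of density one at the bifurcation point. The small divisors are controlled by making the lapse complex: (i) the essential part of the linearized equation becomes coercive, and (ii) a Poisson integral carries the resulting bound back to most real lapses.

## 1. Introduction

Let $g$ be a Lorentzian metric on $\mathbb R^4$ and $\phi$ a real scalar field, subject to

$$\mathrm{Ric}=2\,d\phi\otimes d\phi-(3+2\phi^2)\,g,\qquad \Box_g\phi+2\phi=0. \tag{1.1}$$

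These are the Einstein–Klein–Gordon equations with cosmological constant $-3$ and squared mass $-2$. We consider spherically symmetric solutions with a regular center. In outgoing null coordinates,

$$g=-G^2fN^2dt^2-2GN\,dt\,dr+r^2\gamma , \tag{1.2}$$

where $\gamma$ is the unit round metric, $G$ and $f$ depend on $(t,r)$, and $G\to1$ as $r\to\infty$. The constant $N$ is the lapse on the conformal boundary, where we impose $r\phi=0$. Anti-de Sitter space (AdS) has $G=1$, $f=1+r^2$, $\phi=0$.

AdS is conjectured to be unstable under reflecting boundary conditions [2]. For scalar fields there is strong numerical evidence [3], and for massless Vlasov matter a proof [4]. Certain small data are nevertheless expected to oscillate forever. Dias, Horowitz and Santos [5] found such solutions perturbatively in vacuum. Maliborski and Rostworowski [6] constructed them formally and numerically for a massless scalar field, and massive fields were treated likewise in [7]. Whether these expansions describe actual solutions has been an open problem.

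The rigorous results known to us concern other situations.

- Semilinear model equations on a fixed background have periodic solutions, by work of Chatzikaleas and Smulevici [8], Berti, Langella and Silimbani [9], Silimbani [10], and Ficek and Maliborski [11].
- Boson stars [12] have a complex field and a stationary metric.
- Chruściel [13] constructs periodic solutions by analytic continuation from elliptic boundary value problems. To our knowledge this does not yield real solutions with reflecting boundary conditions.

The Einstein equations are quasilinear, their constraints are nonlocal, and every linear frequency of (1.1) is an integer multiple of the lowest one. We prove existence in spite of this.

**Theorem 1.1.** *There is a measurable set $\mathcal C\subset(0,1)$, with $|(0,\rho)\setminus\mathcal C|=O(\rho^M)$ as $\rho\to0$ for every $M$, such that for each $s\in\mathcal C$ the system (1.1) has a smooth solution on $\mathbb R^4$ of the form (1.2), with $N=1+s$ and the following properties.*

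1. *$G,f,\phi$ are $\pi$-periodic in $t$, and $f>0$.*
2. *With $r=\tan y$, both $\cos^2y\,g$ and $r\phi$ extend smoothly to $y=\pi/2$. There $r\phi=0$ and the induced metric is $-N^2dt^2+\gamma$.*
3. *$r\phi=\sqrt{2s}\,\sin2y\,\cos2(t+y)+O(s^{3/2})$ in $C^5$, and the total mass is $\pi s+O(s^2)$.*
4. *$g$ has no timelike Killing field.*

The method comes from Banerjee and Niedermaier [1]; see also [14]. They rotate the lapse into the complex plane and keep the coordinates real. The wave operator then has a definite imaginary part, and resolvent bounds follow from its numerical range. In [1] this produces semigroups on a fixed background. Here we apply it to the linearized Einstein equations, in four steps.

- **(a)** The system reduces to one Hamiltonian equation, in which $N$ multiplies the gradient of the total mass.
- **(b)** An explicit calculation shows that the lowest mode is nondegenerate. This gives a formal solution to all orders.
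- **(c)** For complex $N$, the high-frequency part of the linearization has an imaginary part comparable to the energy form. Its inverse defines a positive harmonic function of $N$, which bounds the Lorentzian inverse for most real $N$.
- **(d)** An iteration, holomorphic in $N$ at each stage, corrects the formal solution to a true one.

Several further ingredients have known antecedents. The null reduction follows Christodoulou [15], and the renormalized mass follows Holzegel and Warnick [16]. Selection rules like the one in (b) were found by Craps, Evnin and Vanhoof [17]. Straightening the principal part by a change of variables is familiar from standing water waves [18], and decay across nonresonant frequencies from Craig and Wayne [19]. The estimate in (c) is akin to spectral averaging [20] and replaces the eigenvalue variation used by Berti and Bolle [21].

Sections 2–5 carry out (a)–(d). Appendix A evaluates the resonant integrals, and Appendix B treats the constraints and the axis.

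## 2. Reduction to a Hamiltonian equation

### 2.1 The mass functional

**Standing notation.** Put $\mathbb T=\mathbb R/\pi\mathbb Z$ and $I=[0,\pi/2]$, and let $\langle\cdot\rangle$ be the mean over $\mathbb T\times I$. The unknown $\psi=r\phi$ and its variations $\chi$ vanish at $y=0,\pi/2$. At each fixed $t$ define

$$\phi=\psi\cot y,\qquad p=\phi_y\sin y,\qquad G=\exp\Big(-\int_y^{\pi/2}p^2\cot y'\,dy'\Big),$$

$$2G\varpi=\int_0^yG\big[\psi_y^2\sin^2y'+(1+\psi^2)p^2\big]dy',\qquad H(\psi)=\varpi|_{y=\pi/2}, \tag{2.1}$$

$$f=1+r^2+\psi^2-\frac{2\varpi}{r},\qquad c=Gf\cos^2y,\qquad U=\frac{G(\psi^2+2\varpi\cot y)}{\sin^2y}.$$

The functional $H$ is the total mass. For smooth $\psi$, the functions $\phi,G,c,U,\varpi/y^3$ are smooth on $I$, and $G=c=1$ at $y=\pi/2$.

**Proposition 2.1.** *The $L^2(I)$ gradient of $H$ is $\nabla H(\psi)=-(c\psi_y)_y+U\psi$. If $\psi\in C^\infty(\mathbb T\times I)$ is real, small in $C^2$, and satisfies*

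$$F(\psi):=2\psi_{ty}+N\,\nabla H(\psi)=0 \tag{2.2}$$

*with $N>0$, then (1.2) and $\phi$ give a smooth solution of (1.1) with properties 1 and 2 of Theorem 1.1.*

*Proof.* In the variable $r$ the definitions read $G_r=Gr\phi_r^2$ and $(2G\varpi)_r=Gr^2[\psi_r^2+(1+\psi^2)\phi_r^2]$. Since $r^2\phi_r=r\psi_r-\psi$, they are equivalent to

$$G_r=Gr\phi_r^2,\qquad (rGf)_r=G(1+3r^2+2\psi^2). \tag{2.3}$$

These are the $rr$ and angular components of the Einstein equations. In particular $r(Gf)_r=G(2r^2+\psi^2+2\varpi/r)$.

Denote variations by a dot, with $\dot\psi=\chi$. Exchanging the order of integration in the term containing $\dot G$ gives

$$\begin{aligned}\dot H&=\int_0^\infty G\big[r^2\psi_r\chi_r+r^2(f-r^2)\phi_r\dot\phi_r+r^2\phi_r^2\psi\chi\big]dr\\&=\int_0^\infty\big[Gr^2f\phi_r\dot\phi_r-2G\psi\chi+(Gr\psi\chi)_r\big]dr .\end{aligned}$$

Boundary terms vanish because $\psi,\chi=O(1/r)$ at infinity. Hence $\nabla H\,dy=-[r^{-1}(r^2Gf\phi_r)_r+2G\psi]\,dr$, which is the stated formula. Moreover

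$$Gr(\Box_g\phi+2\phi)=-2N^{-1}\psi_{tr}+r^{-1}(r^2Gf\phi_r)_r+2G\psi ,$$

so (2.2) is the Klein–Gordon equation. The remaining Einstein equations and smoothness on the axis are shown in Appendix B. Finally $c>0$ for small $\psi$, and $\cos^2y\,g=-N^2Gc\,dt^2-2NG\,dt\,dy+\sin^2y\,\gamma$. ∎

For every periodic $\psi$, solution or not, $F(\psi)\psi_t$ integrates to boundary terms and a time derivative. Thus

$$\langle F(\psi)\,\psi_t\rangle=0. \tag{2.4}$$

### 2.2 Structure of the Hessian

For $0<\sigma\le1/2$ let

$$\mathcal U_\sigma=\{(t,y)\in\mathbb C/\pi\mathbb Z\times\mathbb C:\ |\mathrm{Im}\,t|<\sigma,\ \mathrm{dist}(y,I)<\sigma\}.$$

For holomorphic functions, $|\cdot|_{\sigma,n}$ is the supremum over $\mathcal U_\sigma$ of the derivatives of order at most $n$, and $|\cdot|_\sigma=|\cdot|_{\sigma,0}$. Division by $y$ is the operation $\psi/y=\int_0^1\psi_y(t,\theta y)\,d\theta$. So $F$ and $c$ are holomorphic maps from the ball $|\psi|_{\sigma,3}<1$ to bounded holomorphic functions on $\mathcal U_\sigma$, with bounds independent of $\sigma$.

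Write $\chi^\flat=\chi/y$. We call an operator, acting at each fixed $t$, *of Hardy type* if it is a finite sum of terms

$$a\chi^\flat,\qquad a\,y^{-n}\!\int_0^y y'^{\,n-1}a'\chi^\flat\,dy'\quad(n\geq1),\qquad a\int_Ia'\chi^\flat\,dy', \tag{2.5}$$

with bounded holomorphic coefficients $a,a'$. This class is preserved by near-identity holomorphic changes of $y$ that fix both endpoints. Hardy's inequality and direct integration give, for such an operator $\mathcal V$,

$$\|\mathcal V\chi\|_{L^2(I)}\le C\|\chi_y\|_{L^2(I)},\qquad\|\mathcal V\chi\|_{L^1(I)}\le C\|\chi\|_*, \tag{2.6}$$

where $\|\chi\|_*:=\sup_Iy^{-1/2}|\chi|\le\|\chi_y\|_{L^2(I)}$.

**Lemma 2.2.** *One has $H''(\psi)\chi=-(c\chi_y)_y+\mathcal V(\psi)\chi$, where $\mathcal V(\psi)$ is symmetric and of Hardy type. Its coefficients depend holomorphically on $\psi$ in the norm $|\cdot|_{\sigma,3}$. Each term is even in $\psi$ and vanishes at $\psi=0$.*

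*Proof.* Symmetry is inherited from $H''$. We have $\mathcal V\chi=U\chi+\dot U\psi-\dot c_y\psi_y-\dot c\,\psi_{yy}$, and (2.3) gives

$$c_y=G\big[\psi^2(\cot y-\sin2y)+2\varpi(\cot^2y+2\cos^2y)\big].$$

So $\mathcal V\chi$ is a combination of $\chi$, $\dot G$ and $\dot\varpi/y^2$ with bounded coefficients. An integration by parts yields

$$\dot G/G=2\phi_y\cos^2y\;\chi+2\int_y^{\pi/2}(\phi_y\sin y'\cos y')_y\,\chi\cot y'\,dy',$$

which is of Hardy type.

Next, linearize $2\varpi_y=\psi_y^2\sin^2y+(1+\psi^2-2\varpi\cot y)p^2$. This gives $(2G\dot\varpi)_y=y^2(a_1\chi^\flat_y+a_2\chi^\flat)$ with holomorphic $a_1,a_2$. Therefore

$$2G\dot\varpi=y^2a_1\chi^\flat+\int_0^yy'\big(y'a_2-2a_1-y'\partial_ya_1\big)\chi^\flat\,dy',$$

and $\dot\varpi/y^2$ is of Hardy type too. The remaining assertions can be read off these formulas. ∎

## 3. The formal solution

Set $N=1+s$, and expand $H=H_2+H_4+\dots$, where $2H_2=\int_I\psi_y^2\,dy$. Let $\mathcal H=L^2(\mathbb T;H^1_0(I))$, with $\|\chi\|^2=\langle|\chi_y|^2\rangle$. The functions

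$$e_{kj}=e^{2ikt}\,\frac{e^{4ijy}-1}{4ij},\qquad k\in\mathbb Z,\quad j\in\mathbb Z\setminus\{0\},$$

form an orthonormal basis. In this basis the form of $2\partial_t\partial_y-\zeta\partial_y^2$ is diagonal, with entries $\zeta-k/j$. The kernel $\mathcal K$ of $L_0=2\partial_t\partial_y-\partial_y^2$ is thus spanned by all the $e_{jj}$. Put

$$\psi_0=\sqrt2\,\sin2y\,\cos2(t+y),\qquad L_1=H_2''+H_4''(\psi_0)=-\partial_y(1+c_1)\partial_y+\mathcal V_1,$$

where $c_1$ and $\mathcal V_1$ are the quadratic parts of $c$ and $\mathcal V$ at $\psi_0$.

**Proposition 3.1.** *The function $\nabla(H_2+H_4)(\psi_0)$ is $L^2$-orthogonal to $\mathcal K$. On $\mathcal K\subset\mathcal H$ the form of $L_1$ is diagonal in the basis $\psi_0,\ \partial_t\psi_0,\ e_{jj}$ $(|j|\ge2)$, with eigenvalues $-2,\ 0,\ \mu_{|j|}$, where*

$$\mu_j=2-4h_j-\frac{j-1}{j^2}-\frac{2(j^2+1)}{j^2(j^2-1)},\qquad h_j=\sum_{i=1}^{2j}\frac{(-1)^{i-1}}{i}. \tag{3.1}$$

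The proof is in Appendix A.

**Remarks.**

(i) Since $h_j\ge7/12$ for $j\geq2$, all $\mu_j\le-1/3$. Also $\mu_j\to\zeta_1:=2-4\log2\approx-0.77$.

(ii) By (2.6), the matrix element of $L_1$ between $e_{j+n,j+n}$ and $e_{jj}$ tends to $\langle(1+c_1)e^{-2in(t+2y)}\rangle$ as $j\to\infty$. Comparing with Proposition 3.1, we find that

$$\text{the mean of }1+c_1\text{ over every ray }t+2y=\text{const}\text{ equals }\zeta_1. \tag{3.2}$$

Along with $\psi$ we construct an advanced time $v$. We require that $v-t$ be periodic in $t$ and that

$$v(t,\pi/2)-v(t,0)=\pi/\zeta \tag{3.3}$$

be independent of $t$. This defines the number $\zeta$. The equation for $v$ is

$$E(\psi,v):=2v_t-Nc(\psi)\,v_y=0. \tag{3.4}$$

**Proposition 3.2.** *There are formal solutions $\psi=\sqrt s\sum_{n\ge0}s^n\psi_n$ and $v=t+2y+\sum_{n\ge1}s^nw_n$ of (2.2), (3.3) and (3.4). The $\psi_n$ and $w_n$ are real trigonometric polynomials in $t$, holomorphic for $\mathrm{dist}(y,I)<1$. Moreover $\zeta=1+\zeta_1s+O(s^2)$.*

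*Proof.* For $R$ in this class of functions, $L_0\chi=R$ can be solved in the class exactly when $R\perp\mathcal K$. This is the Fredholm alternative for one ordinary differential equation per harmonic.

The coefficient of $s^{n+1/2}$ in $F$ is $L_0\psi_n+R_n$, where $R_1=\nabla(H_2+H_4)(\psi_0)\perp\mathcal K$. For $n\ge2$, $R_n$ is $L_1\psi_{n-1}$ plus terms in $\psi_0,\dots,\psi_{n-2}$. By Proposition 3.1 we can add to $\psi_{n-1}$ a finite combination of the $e_{jj}$ that makes $R_n$ orthogonal to $\psi_0$ and to all $e_{jj}$ with $|j|\ge2$. The coefficient of $s^{n+1}$ in (2.4) shows that $R_n\perp\partial_t\psi_0$ as well. So $\psi_n$ exists.

Now write $Nc-1=\sum_{n\geq1}\gamma_ns^n$, so that $\gamma_1=1+c_1$. Equation (3.4) becomes

$$(2\partial_t-\partial_y)w_n=2\gamma_n+\sum_{i=1}^{n-1}\gamma_{n-i}\,\partial_yw_i .$$

It has a solution with constant jump $w_n(t,\pi/2)-w_n(t,0)$ exactly when the right side has the same mean on all rays. For $n=1$ this is (3.2), and the jump is $-\pi\zeta_1$. For $n\ge2$, adding $\varphi(t+2y)$ to $w_{n-1}$ changes the ray means by $2\zeta_1\varphi'$. Since $\zeta_1\ne0$, a trigonometric polynomial $\varphi$ makes them constant. ∎

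## 4. Inverting the linearization through a complex lapse

**Standing assumptions.** The numbers $\rho$ and $\Lambda\ge1/\rho$ are powers of $2$, $\rho$ is small, and $\ell=\Lambda^{-2}$. Constants $C$ do not depend on them. A *family at scale $\Lambda$*, centered at $s_0\in[\rho,2\rho]$, is a pair $(\psi,v)$ with the following properties:

- it is holomorphic for $|s-s_0|<4\ell$ and $(t,y)\in\mathcal U_{1/\Lambda}$, and real for real arguments;
- $\psi$ vanishes at $y=0,\pi/2$, $v-t$ is periodic, and (3.3) holds;
- for $i=0,1$,

$$\rho^i|\partial_s^i(\psi-\sqrt s\,\psi_0)|_{1/\Lambda,5}\le C_0\rho^{3/2},\qquad \rho^i|\partial_s^i(v-t-2y-sw_1)|_{1/\Lambda,5}\le C_0\rho^2 . \tag{4.1}$$

We fix $C_0$ in terms of $\psi_1$ and $w_2$ so that every truncation of the formal solution obeys (4.1) with $C_0/2$, once $\rho$ is small depending on the truncation order. The *error* of a family is $\varepsilon=\sup_s(|F|_{1/\Lambda}+|E|_{1/\Lambda})$.

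### 4.1 Straightening and statement

Put $\tau(t)=v(t,0)$ and

$$\Phi(t,y)=\big(\tau,\ \tfrac12\zeta(v-\tau)\big),$$

with Jacobian determinant $\mathcal J$. This map preserves $y=0$ and $y=\pi/2$, and for real $s$ it is a diffeomorphism of $\mathbb T\times I$. We have $D\Phi=1+O(\rho)$ and $\partial_s\Phi=O(1)$. Hence both $\Phi$ and $\Phi^{-1}$ map $\mathcal U_{\sigma/2}$ into $\mathcal U_\sigma$ whenever $C|\mathrm{Im}\,s|\le\sigma\le1/\Lambda$.

The field $2\partial_t-(Nc+E/v_y)\partial_y$ annihilates $v$. Consequently

$$\big(2\partial_t-(Nc+E/v_y)\partial_y\big)(w\circ\Phi)=\tau'\,\big((2\partial_t-\zeta\partial_y)w\big)\circ\Phi . \tag{4.2}$$

With Lemma 2.2 this gives

$$dF(\psi)(\chi\circ\Phi)=\mathcal J\,(\hat L\chi)\circ\Phi+\partial_y\big(Ev_y^{-1}\partial_y(\chi\circ\Phi)\big),\qquad \hat L=2\partial_t\partial_y-\zeta\partial_y^2+\mathcal W. \tag{4.3}$$

Here $\mathcal W$ is the transform of $N\mathcal V$. It is of Hardy type with bounded coefficients on $\mathcal U_{1/(2\Lambda)}$, holomorphic in $s$, and real symmetric for real $s$. By (4.1), with operator norms from $\mathcal H$ to $L^2$,

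$$\mathcal W=s\mathcal V_1+O(\rho^2),\quad \partial_s\mathcal W=O(1),\quad \zeta=1+\zeta_1s+O(\rho^2),\quad\partial_s\zeta=\zeta_1+O(\rho). \tag{4.4}$$

Thus $\zeta$ plays the role of the lapse in the straightened coordinates. Set $e_*=-\partial_y^2\partial_t\psi_0$ and

$$\eta=\Lambda^{-40},\quad q=\lceil\log^2\Lambda\rceil,\quad\nu=\lfloor\sqrt{\log\Lambda}\rfloor,\quad\sigma_i=\Lambda^{-10}(8q)^{-i},\quad m_i=q/\sigma_i .$$

For $0\le i\le2\nu$ we have $\sigma_i\ge\Lambda^{-11}$ and $\Lambda^{10}\le m_i\le\Lambda^{11}$.

**Theorem 4.1.** *There is a constant $A$ with the following property. For each family at scale $\Lambda$ there is a set $\mathcal G\subset[s_0-\ell,s_0+\ell]$, omitting measure at most $\ell\Lambda^{-1/2}$, such that the following holds for $s_1\in\mathcal G$, $|s-s_1|<10\eta$, $0\le i<2\nu$, and $b$ holomorphic with $|b|_{\sigma_i/2}\le1$.*

*(i) There are $\lambda\in\mathbb C$ and $\chi$ vanishing at $y=0,\pi/2$ with*

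$$|\chi|_{4\sigma_{i+1}}\le\Lambda^A,\qquad|\hat L\chi-b-\lambda e_*|_{4\sigma_{i+1}}\le\Lambda^{-20}.$$

*(ii) There is a periodic $w$ with constant jump $w(t,\pi/2)-w(t,0)$ and*

$$|w|_{4\sigma_{i+1}}\le\Lambda^A,\qquad|(2\partial_t-\zeta\partial_y)w-b|_{4\sigma_{i+1}}\le\Lambda^{-20}.$$

*The solutions are linear in $b$, holomorphic in $s$, and real for real data.*

We prepare two lemmas and postpone their proofs to Section 4.2. Let $\Pi_m$ project onto the time harmonics $|k|\le m$, where $\Lambda^{10}\le m\le\Lambda^{11}$. Let $\mathcal H_m$ be the orthogonal complement of $\partial_t\psi_0$ in $\Pi_m\mathcal H$. The form of $\hat L$ defines a bounded operator $\mathcal A_m(s)$ on $\mathcal H_m$. It is self-adjoint for real $s$, and $\|\partial_s\mathcal A_m\|\le C$.

**Lemma 4.2.** *The operator $\mathcal A_m(s)$ is invertible for $\mathrm{Im}\,s>0$, and*

$$\int_{s_0-\ell}^{s_0+\ell}\|\mathcal A_m(s+i\eta)^{-1}\|^2\,ds\le C\,m^3/\eta . \tag{4.5}$$

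**Lemma 4.3.** *Let $|\mathrm{Im}\,s|\le10\eta$. Suppose $\chi\in\Pi_m\mathcal H$ solves $\Pi_m\hat L\chi=b'$, where $b'=\Pi_{m/2}b'$ is holomorphic on $\mathcal U_{1/m}$.*

*(i) Then $\chi$ is holomorphic on $\mathcal U_{1/m}$, with $|\chi|_{1/m,1}\le Cm^3(\|\chi\|+|b'|_{1/m})$.*

*(ii) If $|e^{2\pi ik/\zeta}-1|\ge\Lambda^{-3}$ for $m-\Lambda^2\le|k|\le m$, then*

$$\|(1-\Pi_m)\mathcal W\chi\|_{L^1(\mathbb T\times I)}\le C\Lambda^2e^{-\Lambda/2}\|\chi\|.$$

*Proof of Theorem 4.1.* Let $\mathcal G$ consist of the $s_1$ that satisfy, for all $i<2\nu$:

1. $\|\mathcal A_{m_i}(s_1+i\eta)^{-1}\|\le\Lambda^{38}$;
2. $\mathrm{dist}(k/\zeta(s_1),\mathbb Z)\ge\Lambda^{-3}$ for $m_i-\Lambda^2\le k\le m_i$;
3. $\mathrm{dist}(k/\zeta(s_1),\mathbb Z)\ge\Lambda^{-13}$ for $1\le k\le\Lambda^{11}$.

By (4.5) and Chebyshev's inequality, condition 1 removes measure at most $C\Lambda^{33+40-76}=C\ell/\Lambda$ for each $i$. By (4.4), the set where $\mathrm{dist}(k/\zeta,\mathbb Z)<\delta$ has measure at most $C\delta(\ell+1/k)$. So condition 2 removes at most $C\ell/\Lambda$ for each $i$, and condition 3 at most $C\ell/\Lambda$. The total is below $\ell\Lambda^{-1/2}$.

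Now let $|s-s_1|<10\eta$ and $m=m_i$. Since $\eta\Lambda^{38}\ll1$, a Neumann series gives $\|\mathcal A_m(s)^{-1}\|\le2\Lambda^{38}$. Conditions 2 and 3 give $|e^{2\pi ik/\zeta(s)}-1|\ge\Lambda^{-3}$ and $\ge\Lambda^{-13}$ in the respective ranges of $|k|$.

(i) Inverting $\mathcal A_m(s)$, we solve $\Pi_m\hat L\chi=\Pi_{m/2}b+\lambda e_*$ with $\|\chi\|+|\lambda|\le C\Lambda^{38}$. By Lemma 4.3(i), both $\chi$ and the residual

$$R=\hat L\chi-b-\lambda e_*=(1-\Pi_m)\mathcal W\chi-(1-\Pi_{m/2})b$$

are bounded on $\mathcal U_{1/m}$ by a fixed power of $\Lambda$. The harmonics of $b$ decay like $e^{-\sigma_i|k|}$. With Lemma 4.3(ii), this gives $\|R\|_{L^1(\mathbb T\times I)}\le\Lambda^Ce^{-q/2}$.

Cauchy's estimate bounds the gradient of $R$ on $\mathbb T\times I$ by $\Lambda^C$. Interpolating with the $L^1$ bound gives $\sup_{\mathbb T\times I}|R|\le\Lambda^Ce^{-q/6}$. Now apply the two-constants theorem on discs of radius $1/m$ centered at real points, first in $y$ and then in $t$. We obtain $|R|_{1/(2m)}\le\Lambda^Ce^{-q/C}\le\Lambda^{-20}$. Since $1/(2m)=4\sigma_{i+1}$, this proves (i).

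(ii) For $|k|\le m$ take

$$w_k(y)=a_ke^{4iky/\zeta}-\zeta^{-1}\int_0^ye^{4ik(y-y')/\zeta}\,b_k(y')\,dy'.$$

Choose $a_0=0$, and for $k\ne0$ choose $a_k$ so that $w_k(\pi/2)=w_k(0)$. Then $|a_k|\le C\Lambda^{13}$. The residual is $-(1-\Pi_m)b$, which is at most $\Lambda^Ce^{-q/2}$ on $\mathcal U_{1/(2m)}$. ∎

### 4.2 Proofs of the lemmas

*Proof of Lemma 4.2.* Define $\mathsf T:L^2\to\mathcal H_m$ by $(\xi,\mathsf Tb)_{\mathcal H}=\langle\xi^*b\rangle$, and let $\mathsf De_{kj}=(k/j)e_{kj}$. Then $\mathcal A_m=\zeta-\mathsf D+\mathsf T\mathcal W$ and $\mathsf D=-2\mathsf T\partial_t\partial_y$. Let $P$ project onto $|j|\le J$, and put $Q=1-P$. Since $\|e_{kj}\|_{L^2}\le C/|j|$,

$$\|\mathsf T\|_{\rm HS}^2\le Cm,\qquad\|Q\mathsf T\|\le CJ^{-1/2}.$$

*Low modes.* By (4.4),

$$\mathcal M:=P\mathcal A_mP=P\big(1-\mathsf D+s(\zeta_1+\mathsf T\mathcal V_1)\big)P+O(\rho^2).$$

On the range of $P$, the operator $1-\mathsf D$ is bounded below by $1/J$ off its kernel. For $\chi\in\mathcal K$, the derivative $\chi_y$ depends on $t+2y$ only. So (3.2) shows that on $\mathcal K$ the form of $\zeta_1+\mathsf T\mathcal V_1$ is that of $L_1$. On $\mathcal K\cap\mathcal H_m$ this form is at most $-1/3$, by Proposition 3.1. Hence $\|\mathcal M^{-1}\|\le C/\rho$, with $C$ independent of $J$, once $\rho$ is small depending on $J$.

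*High modes.* The Schur complement on $Q\mathcal H_m$ is

$$\mathcal S=\zeta-\mathsf D+Q\mathsf TZ,\qquad Z=\big(\mathcal W-\mathcal WP\mathcal M^{-1}P\mathsf T\mathcal W\big)Q .$$

By (4.4), $\|Z\|\le C\rho$ and $\|\partial_sZ\|\le C$, again independently of $J$. We fix $J$ so large that $\|\partial_s\mathcal S-\zeta_1\|\le1/4$. The operator $\mathcal S$ is self-adjoint for real $s$. Integrating vertically from the real axis gives the coercivity estimate

$$\tfrac12\,\mathrm{Im}\,s\,\|\chi\|^2\le-\mathrm{Im}\,(\chi,\mathcal S\chi)\le2\,\mathrm{Im}\,s\,\|\chi\|^2,\qquad \mathrm{Im}\,s>0 . \tag{4.6}$$

So $\mathcal S$ is invertible, with $\|\mathcal S^{-1}\|\le2/\mathrm{Im}\,s$. Then $\mathcal A_m$ is invertible too, and $\|\mathcal A_m^{-1}\|\le C/\rho+C\|\mathcal S^{-1}\|$.

*Return to the real axis.* The function

$$\mathfrak h(s)=\mathrm{Im}\,\mathrm{tr}\,(\mathsf T^*Q\mathcal S^{-1}Q\mathsf T)$$

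is harmonic for $\mathrm{Im}\,s>0$. By (4.6) it is positive and comparable to $\mathrm{Im}\,s\,\|\mathcal S^{-1}Q\mathsf T\|_{\rm HS}^2$. In particular $\mathfrak h(s_0+i\eta+i\ell)\le Cm/\ell$.

Apply the Poisson formula in the upper half-disc with center $s_0+i\eta$ and radius $2\ell$. Seen from $s_0+i\eta+i\ell$, its Poisson kernel is at least $1/(C\ell)$ on the middle half of the diameter. Positivity of $\mathfrak h$ therefore gives

$$\int_{s_0-\ell}^{s_0+\ell}\mathfrak h(s+i\eta)\,ds\le Cm,\qquad\text{hence}\qquad\int_{s_0-\ell}^{s_0+\ell}\|\mathcal S(s+i\eta)^{-1}Q\mathsf T\|^2ds\le Cm/\eta .$$

Finally $\mathcal S=\zeta+Q\mathsf T(2\partial_t\partial_y+Z)$, and the bracket has norm at most $Cm$ from $\mathcal H_m$ to $L^2$. Thus $\|\mathcal S^{-1}\|\le C+Cm\|\mathcal S^{-1}Q\mathsf T\|$, and (4.5) follows. ∎

*Proof of Lemma 4.3.* (i) The equation reads $\zeta\chi_{yy}=2\chi_{ty}+\Pi_m\mathcal W\chi-b'$. By (2.6) it bounds $\chi_{yy}$ in $L^2$, and hence $\chi_y(\cdot,0)$ in $L^2(\mathbb T)$, by $Cm(\|\chi\|+|b'|_{1/m})$. It also gives

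$$\chi_y(y)=e^{2y\partial_t/\zeta}\chi_y(0)+\zeta^{-1}\int_0^ye^{2(y-y')\partial_t/\zeta}\big(\Pi_m\mathcal W\chi-b'\big)(y')\,dy' .$$

Consider this equation for complex $y$ with $\mathrm{dist}(y,I)<1/m$, integrating along segments from $0$. The exponentials are uniformly bounded on $\Pi_mL^2(\mathbb T)$. Terms of the third kind in (2.5) are known holomorphic functions of $y$, of size $C\|\chi\|$ in $L^2(\mathbb T)$. The other terms are bounded at $y$ by $C\sup_{0\le\theta\le1}\|\chi_y(\theta y)\|_{L^2(\mathbb T)}$.

Volterra iteration thus produces a holomorphic solution bounded by $Cm(\|\chi\|+|b'|_{1/m})$. By Gronwall's inequality it coincides with $\chi_y$ on $I$. As $\chi$ has degree at most $m$ in $t$, the claim follows.

(ii) Let $m-\Lambda^2\le|k|\le m$. Then $4ik\chi_k'-\zeta\chi_k''=B_k:=-(\mathcal W\chi)_k$. With $\kappa=4k/\zeta$,

$$\chi_k(y)=a\,\frac{e^{i\kappa y}-1}{i\kappa}-\zeta^{-1}\int_0^y\frac{e^{i\kappa(y-y')}-1}{i\kappa}\,B_k(y')\,dy' .$$

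The condition at $y=\pi/2$ gives $|a|\le C\Lambda^3\|B_k\|_{L^1}$. Since $|e^{i\kappa y}-1|/|\kappa|\le C(y/|k|)^{1/2}$, we get $\|\chi_k\|_*\le C\Lambda^{3}m^{-1/2}\|B_k\|_{L^1}$. Holomorphy of $\mathcal W$ in $t$ and (2.6) give, for all $k$,

$$\|(\mathcal W\chi)_k\|_{L^1}\le C\sum_{k'}e^{-|k-k'|/\Lambda}\|\chi_{k'}\|_* . \tag{4.7}$$

Put $d(k)=\max(0,|k|-m+\Lambda^2)$ and $Y=\max_{|k|\le m}e^{d(k)/(2\Lambda)}\|\chi_k\|_*$. Where $d(k)>0$, the two bounds imply

$$e^{d(k)/(2\Lambda)}\|\chi_k\|_*\le C\Lambda^4m^{-1/2}\,Y\le Y/2 .$$

So the maximum is attained where $d=0$, and $Y\le C\|\chi\|$. Now (4.7) gives $\|(\mathcal W\chi)_k\|_{L^1}\le C\Lambda e^{-d(k)/(2\Lambda)}\|\chi\|$. Summing over $|k|>m$ proves (ii). ∎

## 5. Periodic spacetimes from the iteration

Fix $A'=4A+200$, where we may assume $A\geq0$, and put $\Lambda'=\Lambda^{20}$, so that $\eta=\Lambda'^{-2}$.

**Lemma 5.1.** *Let $(\psi,v)$ be a family at scale $\Lambda$ with error $\varepsilon\le\Lambda^{-A'}$. Divide $[s_0-\ell,s_0+\ell]$ into intervals of length $2\eta$, and let $s_0'$ be the center of one that meets $\mathcal G$. Then there is a holomorphic pair $(\psi',v')$ on $\{|s-s_0'|<8\eta\}\times\mathcal U_{\Lambda^{-11}}$, real for real arguments and obeying the boundary conditions, such that on this domain*

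$$|\psi'-\psi|+|v'-v|\le\Lambda^{A'/2}\varepsilon,\qquad|F(\psi')|+|E(\psi',v')|\le\Lambda^{-\nu}.$$

*Proof of Theorem 1.1.* Fix $M\ge1$, put $\Lambda_0=\rho^{-2M}$, and set $\Lambda_{n+1}=\Lambda_n^{20}$. Truncate the series of Proposition 3.2 at an order exceeding $2MA'$. For $\rho$ small depending on $M$, the truncation has error at most $\Lambda_0^{-A'}$. Dividing $[\rho,2\rho]$ into intervals of length $2\Lambda_0^{-2}$ gives initial families at scale $\Lambda_0$.

We apply Lemma 5.1 repeatedly. The new error is at most $\Lambda_n^{-\nu(\Lambda_n)}$, which is below $\Lambda_{n+1}^{-A'}$ once $\nu(\Lambda_0)\ge20A'$. By Cauchy's estimates, step $n$ changes the norms in (4.1) by at most $C\Lambda_n^{95-A'/2}\le\Lambda_n^{-4}$. These changes sum to less than $\rho^3$, so (4.1) persists and the induction continues.

Step $n$ discards at most the fraction $\Lambda_n^{-1/2}$ of each interval. The set of $s$ never discarded thus omits measure at most $2\rho^{M+1}$ from $[\rho,2\rho]$. For such $s$, the errors decay faster than every power of $\Lambda_n$, because $\nu(\Lambda_n)\to\infty$. So do all derivatives of the corrections on $\mathbb T\times I$. The approximations therefore converge in $C^\infty(\mathbb T\times I)$ to a real solution of (2.2) satisfying the first bound in (4.1).

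We define $\mathcal C$ by making this construction on each small dyadic interval, letting $M=M(\rho)$ tend to infinity slowly enough. Proposition 2.1 gives properties 1 and 2. Property 3 follows from (4.1) and $H_2(\psi_0)=\pi$.

For property 4, suppose a timelike Killing field exists. Its average over rotations is a timelike Killing field tangent to the axis. Then $\mathrm{Ric}(n,n)$ is constant along the axis, where $n$ is the unit tangent. But $\phi(t,0)=2\sqrt{2s}\cos2t+O(s^{3/2})$, so (1.1) gives

$$\mathrm{Ric}(n,n)=3+2\phi^2+2(n\phi)^2=3+s\,(16+48\sin^22t)+O(s^2).$$

This is not constant. ∎

*Proof of Lemma 5.1.* Throughout, $\Phi$ and $\hat L$ are those of the given family. All steps are holomorphic in $s$ and preserve reality.

*Correction of $\psi$.* Start with $\psi^{(0)}=\psi$, and write $F_i=F(\psi^{(i)})$. For $0\le i<\nu$, apply Theorem 4.1(i) to $b=(F_i/\mathcal J)\circ\Phi^{-1}$, and set $\psi^{(i+1)}=\psi^{(i)}-\chi\circ\Phi$. Cauchy's estimates give

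$$|\chi\circ\Phi|_{\sigma_{i+1},3}\le\Lambda^{A+34}|F_i|_{\sigma_i}.$$

Assume inductively that $|F_j|_{\sigma_j}\le\Lambda^{-j}\varepsilon$ for $j\le i$. The Taylor remainder of $F$ about $\psi$, and the last term in (4.3), are then at most $C\Lambda^{2A+68}\varepsilon|F_i|_{\sigma_i}$ on $\mathcal U_{\sigma_{i+1}}$. Therefore

$$F_{i+1}=-\lambda\,\mathcal J\,e_*\circ\Phi+R_i,\qquad|R_i|_{\sigma_{i+1}}\le C\Lambda^{-20}|F_i|_{\sigma_i}.$$

Now apply (2.4) to $\psi^{(i+1)}$. We have $\mathcal Je_*\circ\Phi=e_*+O(\rho)$ and $\partial_t\psi^{(i+1)}=\sqrt s\,(\partial_t\psi_0+O(\rho))$. Since $\langle e_*\partial_t\psi_0\rangle=\|\partial_t\psi_0\|^2\neq0$, it follows that $|\lambda|\le C|R_i|_{\sigma_{i+1}}$. Hence $|F_{i+1}|_{\sigma_{i+1}}\le\Lambda^{-1}|F_i|_{\sigma_i}$, which closes the induction. Put $\psi'=\psi^{(\nu)}$. Then $|\psi'-\psi|_{\sigma_\nu,3}\le2\Lambda^{A+34}\varepsilon$.

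*Correction of $v$.* Start with $v^{(\nu)}=v$, and write $E_i=E(\psi',v^{(i)})$. Then $|E_\nu|_{\sigma_\nu}\le C\Lambda^{A+34}\varepsilon$. For $\nu\le i<2\nu$, apply Theorem 4.1(ii) to $b=(E_i/\tau')\circ\Phi^{-1}$, and set $v^{(i+1)}=v^{(i)}-w\circ\Phi$. This preserves (3.3), with a new constant.

The expression $E$ is linear in $v$, and its coefficient $Nc(\psi')$ differs from the one in (4.2) by at most $C\Lambda^{A+34}\varepsilon$. Thus

$$|E_{i+1}|_{\sigma_{i+1}}\le C\big(\Lambda^{-20}+\Lambda^{2A+46}\varepsilon\big)|E_i|_{\sigma_i}\le\Lambda^{-1}|E_i|_{\sigma_i}.$$

Put $v'=v^{(2\nu)}$. Summing the corrections gives the asserted bounds. ∎

## 6. Conclusions

The lowest mode of a conformal-mass scalar field on AdS continues to exact, globally regular, periodic solutions of the Einstein equations, for a set of periods of density one at the bifurcation point. In particular there are non-stationary solutions of arbitrarily small mass that never form a black hole. The complex lapse supplies the resolvent bound (4.5), so the perturbed eigenvalues never have to be computed or tracked.

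The theorem does not cover the massless field of [6], for which the linearized equation has a singular potential at infinity. Nor does it cover higher modes or the vacuum geons of [5], and it makes no claim about stability. Apart from its use of the reduction to one space dimension, the argument depends on the model through the regularity of (2.2) at infinity, Lemma 2.2 and Proposition 3.1. These are the points an extension to other masses would have to address.

## Appendix A. The resonant integrals

We prove Proposition 3.1. Since $\psi_y^2\sin^2y+p^2=\psi_y^2-(\psi^2\cot y)_y$, expansion of (2.1) gives

$$2H_4=\int_Ip^2B\,dy,\qquad B=\frac{\psi^2}{\sin^2y}-\cot y\int_0^y\psi_y^2\,dy' .$$

Let $\mathcal Q$ be the time average of $H_4$ on $\mathcal K$. We pass to the time $T=t+y$ and from now on take $\partial_y$ at fixed $T$. Then $\psi_{TT}=\psi_{yy}$ and $p=(\psi_T+\psi_y)\cos y-\psi/\sin y$. By energy conservation, the integral in $B$ equals $\int_0^y(\psi_T^2+\psi_y^2)\,dy'$ at fixed $T$. Differentiation shows that

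$$p^2=2\psi^2-\cos^2y\,\partial_y(B\tan y)-\sin y\cos y\,\partial_TB .$$

Multiplying by $B$ and integrating by parts, we find that $4\mathcal Q$ is the time average of $\int_I[4\psi^2B-(2-\cos2y)B^2]\,dy$.

Put $\alpha=2y$, $\kappa=\cot(\alpha/2)$, $\mathsf s_n=\sin(n\alpha)/n$ and $\mathsf s_0=\alpha$. All integrals below are over $0\le\alpha\le\pi$. Write $\psi=\sum_{j\ne0}a_j\sin(j\alpha)e^{2ijT}$, with $a_{-j}=-a_j^*$. The bilinear coefficients of $\psi^2$ and $B$ are

$$P_{jk}=\sin j\alpha\,\sin k\alpha,\qquad B_{jk}=(1+\kappa^2)P_{jk}-2jk\,\kappa\,\mathsf s_{j+k}.$$

Both are unchanged when the two indices change sign together. Thus

$$8\mathcal Q=\sum_{j+k+l+m=0}S(jk|lm)\,a_ja_ka_la_m,$$

$$S(jk|lm)=\int\big[2P_{jk}B_{lm}+2P_{lm}B_{jk}-(2-\cos\alpha)B_{jk}B_{lm}\big].$$

We need only the terms with at least two indices in $\{\pm1\}$. For positive integers $a,b$, orthogonality and the Fejér integral give

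$$\int\mathsf s_a\mathsf s_b=\frac{\pi\delta_{ab}}{2a^2},\qquad\int(1+\kappa^2)\,\mathsf s_a\mathsf s_b=\frac{2\pi}{\max(a,b)}. \tag{A.1}$$

Also $\int\cos\alpha\;\mathsf s_a\mathsf s_b=0$ when $a-b$ is even.

**Pairings that contain $(1,1)$.** Since $B_{11}=2P_{11}=2\sin^2\alpha$, we get $S(11|jm)=4jm\int\sin^3\alpha\;\mathsf s_{j+m}$. This vanishes for $j+m=-2$.

**Pairings $(1j|1m)$.** Here $B_{1j}=2j\kappa(\mathsf s_j-\mathsf s_{j+1})$, and therefore

$$S(1j|1m)=4jm\int\Big[(1+\cos\alpha)(\mathsf s_j\mathsf s_m-\mathsf s_{j+1}\mathsf s_{m+1})-\kappa^2(\mathsf s_j-\mathsf s_{j+1})(\mathsf s_m-\mathsf s_{m+1})\Big].$$

Take $j=n-1$ and $m=-n-1$ with $n\ge2$. By (A.1), the two products in the bracket each integrate to $-\pi/(2n^2)$, so their difference vanishes. Hence no term of $\mathcal Q$ couples $a_1^2$ to $a_{n-1}a_{-n-1}$ for $n\geq2$. Taking instead $m=j\neq0,-1$, (A.1) gives

$$S(1,j|-1,-j)=-4\pi\,\frac{j-1}{j+1}. \tag{A.2}$$

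**The pairing $(1,-1|j,-j)$ for $j\ge1$.** We have $B_{1,-1}=2\alpha\kappa-2(1+\cos\alpha)$. Inserting this gives

$$S(1,-1|j,-j)=-2j^2\!\int\alpha\kappa\,(B_{1,-1}+2\alpha\sin\alpha)+\int\sin^2j\alpha\,\big[2\alpha\kappa(1+\kappa^2)-4\kappa^2+4(1+\cos\alpha)\big].$$

From $\int\alpha\kappa=2\pi\log2$ and $\int\alpha^2(1+\kappa^2)=8\pi\log2$, the first integral equals $8\pi\log2-2\pi$.

In the second integral we use $(\kappa^2)'=-\kappa(1+\kappa^2)$, integrate by parts, and apply (A.1). The result is $2jX_{2j}-4\pi j+4\pi$, where $X_n=\int\alpha(1+\kappa^2)\sin n\alpha$. These numbers satisfy

$$X_0=0,\qquad X_1=4\pi\log2,\qquad X_{n+1}-2X_n+X_{n-1}=4\pi(-1)^n/n,$$

so $X_{2j}=8\pi j(\log2-h_j)$. Altogether,

$$S(1,-1|j,-j)=4\pi\big[j^2(1-4h_j)-j+1\big]. \tag{A.3}$$

For $j=1$ this equals $-4\pi$.

**Conclusion.** Let $\beta_j=2|a_j|$. Up to terms at least cubic in the modes $|j|\ge2$,

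$$H_2+\mathcal Q=\frac\pi2\sum_{j\ge1}j^2\beta_j^2-\frac\pi8\beta_1^4+\frac{\beta_1^2}{16}\sum_{j\ge2}\Sigma_j\beta_j^2 .$$

Here $\Sigma_j$ is the sum of (A.3) and of (A.2) evaluated at $j$ and at $-j$. The function $\psi_0$ has $\beta_1^2=2$ and is a critical point. Relative to $H_2''$, the Hessian there has eigenvalue $-2$ along $\psi_0$ and $0$ along $\partial_t\psi_0$. On the modes $\pm j$ its eigenvalue is $1+\Sigma_j/(4\pi j^2)=\mu_j$. ∎

## Appendix B. The remaining equations and the axis

Let $u=Nt$ and $\mathcal E=\mathrm{Ric}-2\,d\phi\otimes d\phi+(3+2\phi^2)g$. By (2.3), the $rr$ and angular components of $\mathcal E$ vanish. Since $g^{uu}=g_{rr}=0$, there is a function $\vartheta$ with

$$\mathcal E-\tfrac12(\mathrm{tr}\,\mathcal E)\,g=\vartheta\,du^2-\tfrac12(\mathrm{tr}\,\mathcal E)\,r^2\gamma .$$

The Bianchi identity and the Klein–Gordon equation make this tensor divergence free:

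$$-\frac{(r^2\vartheta)_r}{Gr^2}\,du+\frac{\mathrm{tr}\,\mathcal E}{r}\,dr=0 .$$

So $\mathrm{tr}\,\mathcal E=0$, and $r^2\vartheta$ is independent of $r$. As $G,f,\phi$ are smooth up to $r=0$, we have $\vartheta=O(1/r)$. Hence $\vartheta=0$, and all of (1.1) holds for $r>0$.

Near the axis choose a second null coordinate $\underline u$, equal to $u$ at $r=0$. Then $g=-e^{2\beta}du\,d\underline u+r^2\gamma$, with $r,\beta,\phi$ smooth for $\underline u\ge u$, and $e^\beta=G$ on the axis.

The Taylor series of a solution along the axis is determined by the values of $\phi$ and $G$ there. Indeed, (2.3) expresses the $n$-th coefficients in $r$ of $G$ and $f$ through lower coefficients of $\phi$. The Klein–Gordon equation

$$(r^2Gf\phi_r)_r=2r(r\phi_u)_r-2Gr^2\phi$$

expresses $n(n+1)G(u,0)$ times the $n$-th coefficient of $\phi$ through lower ones.

The field equations and the data on the axis are invariant under $(u,\underline u,r)\mapsto(\underline u,u,-r)$. By this uniqueness, the Taylor series of $r$ is odd in $R=(\underline u-u)/2$, and those of $\beta$ and $\phi$ are even. By Whitney's theorem on even functions [22], $r/R$, $\beta$ and $\phi$ are smooth functions of $u+\underline u$ and $R^2$. Finally, $f=1$ on the axis gives $r/R=e^\beta$ there. Thus $g$ and $\phi$ are smooth in the associated Cartesian coordinates. ∎
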